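\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\1}{\mathbf 1}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\RM}{\mathcal R}
\newcommand{\dd}{\mathsf d}
\newcommand{\sa}{\mathsf a}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\renewcommand{\O}{\Omega}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{A Faber--Krahn inequality for Riesz means}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Riesz means
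\[
\RM_\gamma(\O,\lambda)=\sum_j(\lambda-\lambda_j(\O))_+^\gamma
\]
of the Dirichlet eigenvalues of an open set $\O\subset\R^n$. We prove that if $\gamma$ exceeds a constant that depends only on $n$, then for every $\lambda$ the ball maximizes $\RM_\gamma$ among all open sets of the same volume. The deficit controls the square of the asymmetry, so the maximizer is unique whenever the maximum is positive. Thus Luttinger's inequality extends from completely monotone functions to functions that are monotone of finite order. The statement is false for $\gamma<2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Luttinger \cite{Lu} showed that, among open sets of given volume, the ball has the largest Dirichlet heat trace at every time. Hence the ball maximizes $\sum_jf(\lambda_j)$ when $f$ is completely monotone and vanishes at infinity. The proof is by rearrangement and rests on the positivity of the heat kernel. It does not apply when $f$ cuts the spectrum off at a finite energy, because the kernel of $f(-\Delta)$ then changes sign. Here we treat the standard family of such cutoffs.

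\medskip
Let $n\ge2$, let $\O\subset\R^n$ be open with finite measure, and let $\lambda_j(\O)$ be the eigenvalues of its Dirichlet Laplacian. The Riesz means of order $\gamma$ are
\[
\RM_\gamma(\O,\lambda)=\sum_j(\lambda-\lambda_j(\O))_+^\gamma .
\]
Write $B_r=B(0,r)$ and $B=B_1$. We are concerned with the problem
\begin{equation}\label{problem}
\sup\big\{\RM_\gamma(\O,\lambda)\,;\ \O\subset\R^n\text{ open},\ |\O|=|B|\big\}.
\end{equation}

The second term of Weyl's law suggests that maximizers approach a ball as $\lambda\to\infty$. Larson \cite{La} proved results of this kind for families of convex sets and asked whether convexity can be dropped. Frank and Larson obtained convergence to the ball within the class of all convex sets, first for $\gamma\ge1$ \cite{FL1}, and then for $\gamma\ge1/2$, or $\gamma>0$ in the plane \cite{FL2}. In \cite{FL3} they treat disjoint unions of convex sets. They record there that the unrestricted question is open, the obstacle being that little is known about how the maximizers depend on $\lambda$.

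We solve \eqref{problem} for all large $\gamma$, and the answer is exact rather than asymptotic. There is $\gamma_n<\infty$ such that
\begin{equation}\label{main}
\RM_\gamma(\O,\lambda)\le\RM_\gamma(B,\lambda)\quad\text{for all $\gamma\ge\gamma_n$, all $\lambda>0$ and all open $\O$ with $|\O|=|B|$.}
\end{equation}
Theorem \ref{t:main} contains this, together with a stability estimate and the case of equality. Some restriction on $\gamma$ is needed, since \eqref{main} fails for every $\gamma<2$ (Proposition \ref{p:fail}). Our $\gamma_n$ comes from a compactness argument and is not explicit. We do not address the behavior of maximizers for smaller $\gamma$, or the Neumann problem.

\medskip
The method has a parallel in the work of David, Engelstein and Toro \cite{DET} on almost-minimizers of the Alt--Caffarelli functional. An almost-minimizer $u$ solves no equation. They replace it in $\{u>0\}\cap B(x,r)$ by the solution of a linear Dirichlet problem on that same set, turn the energy gap into a distance between the two functions, and recover the geometry of the set from the boundary behavior of the replacement.

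We make such a replacement in $\O\cap B_r$ for every $r$, starting from a radial model function. The positivity set in \cite{DET} is shown to be NTA, whereas our $\O$ is arbitrary. So we take the normal derivative of the replacement on the spherical part of the boundary, and a one-sided barrier stands in for the boundary Harnack principle. The loss in this normal derivative, integrated over $\O$, defines an excess. We show that the excess is comparable to the deficit in Luttinger's inequality, and that it also bounds this deficit at complex times. Riesz means of high order then become small perturbations of the heat trace, uniformly in $\O$ and $\lambda$. Neither existence nor regularity of maximizers is used.

\begin{remark}
The closest earlier result is due to Bucur, Lamboley, Nahon and Prunier \cite{BLNP}, who build on \cite{BDV}. They bound the variation of spectral sums by $\lambda_1(\O)-\lambda_1(B)$ and deduce that the ball remains optimal for small perturbations of $\lambda_1$. This handles the range in which the ground state dominates, and we use it there. For large $\lambda$ about $\lambda^{n/2}$ eigenvalues contribute, and one needs constants that are uniform in the semiclassical limit. For sums of eigenvalues, which correspond to $\gamma=1$, Baur \cite{Ba} showed that the disk is a saddle point infinitely often.
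\end{remark}

The paper is arranged as follows. In Section \ref{s:rep} we construct the replacements and compare their normal derivatives with the heat kernel. The comparison has an error term coming from distant parts of $\R^n\sm\O$, which we control in Section \ref{s:far}. In Section \ref{s:had} we integrate these estimates by means of Hadamard's formula (Theorem \ref{t:deficit}).

In Section \ref{s:opt} we prove \eqref{main}, assuming a stability estimate for the heat trace, and in Section \ref{s:cons} we draw some consequences. The stability estimate is proved in Section \ref{s:lut}, using only Sections \ref{s:rep}--\ref{s:had}.

We write $a\lesssim b$ for $a\le Cb$. Constants depend only on $n$ unless we say otherwise.

\section{Replacements and the heat kernel}\label{s:rep}

In this section we attach to each $x$ with $|x|\ge1$ a number $q(x)$, which measures how much of the complement of $\O$ is felt from $x$ inside $B_{|x|}$. We need a class of sets that is stable under unions and intersections.

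\begin{defn}
A set $\O$ is \emph{admissible} if it is bounded and $|\partial\O|=0$. We set $K=\R^n\sm\O$, let $\lambda_j(\O)$ be the min-max values of the Dirichlet integral on $\{v\in H^1(\R^n)\,;\,v=0\text{ a.e. on }K\}$, and write $Z(\O,z)=\sum_je^{-z\lambda_j(\O)}$ for $\Re z>0$.
\end{defn}

For smooth bounded open sets these are the usual eigenvalues. Fix an admissible $\O$ and a smooth bounded $V_0\ge0$ whose zero set is $\overline\O$. We set $V=kV_0$, and $V\to\infty$ means $k\to\infty$. For $r\ge1$ let $H=-\Delta$ and $H_V=-\Delta+V$ on $B_r$, with Dirichlet conditions. As $V\to\infty$ the eigenvalues of $H_V$ increase to those of $\O\cap B_r$. No constant will depend on $r$, $V$ or $\O$.

The model function, its replacement, their difference, and an associated measure are
\[
w_r=(H+1)^{-1}1,\qquad h_r=(H_V+1)^{-1}1,\qquad\omega_r=w_r-h_r,\qquad dm_r=Vw_rh_r\,dy .
\]
We extend them by zero and often drop the index. We have $0\le h_r\le w_r\le1$, and $w_r,h_r,m_r$ increase with $r$. Also
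\begin{equation}\label{omega}
(H+1)\omega=Vh,\qquad(H_V+1)\omega=Vw .
\end{equation}
Explicitly $1-w_r(y)=I(|y|)/I(r)$, where $I(s)$ is the mean of $e^{s\theta_1}$ over the unit sphere $\Sp$. Since $I'/I$ increases from $0$ to $1$, on $B_r$ we have
\begin{equation}\label{w}
w_r(y)\approx\min(r-|y|,1),\qquad|\nabla w_r|\le1,\qquad w_r+|\nabla w_r|\gtrsim1 .
\end{equation}
By the maximum principle, $w_{r'}\le w_r+r'-r$ for $r'\ge r$.

Now fix $x\in\partial B_r$, and let $\partial_\nu$ be the inner normal derivative at $x$. If $p^V$ is the heat kernel of $H_V$ and $(\lambda_j,\phi_j)$ are its eigenpairs, set
\[
\psi^V_z(y)=\partial_\nu p^V_z(x,y),\qquad u^V=\int_0^\infty e^{-s}\psi_s^V\,ds,\qquad S^V(x,z)=\sum_je^{-z\lambda_j}|\partial_\nu\phi_j(x)|^2 .
\]
We omit the superscript when $V=0$. Thus $u^V$ is the Poisson kernel of $H_V+1$ at $x$, and $S^V(x,z+z')=\langle\psi^V_z,\psi^V_{z'}\rangle$, where $\langle f,g\rangle=\int fg$. For real $s$, $\psi_s^V$ decreases as $V$ grows. We have
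\begin{align}
&0\le\psi^V_s(y)\le\psi_s(y)\lesssim s^{-(n+1)/2}e^{-|x-y|^2/8s},\label{up}\\
&\psi_s(y)\ge c_L\,w(y)\quad\text{if }|x-y|\le L\text{ and }1\le s\le L.\label{low}
\end{align}
The first line follows by comparison with the tangent half-space. The second follows by scaling from the bound
\[
p_s(y,y')\ge c_T\min\Big(1,\frac{(1-|y|)(1-|y'|)}s\Big)s^{-n/2}e^{-C_T|y-y'|^2/s},\qquad s\le T,
\]
for the unit ball \cite{Zh,MS}. In particular $u\gtrsim w$ on $\overline B(x,10)$, and $u(y)\lesssim e^{-|x-y|/4}$ for $|x-y|\ge1$.

The loss in the normal derivative is $q^V(x)=\partial_\nu\omega(x)$. By \eqref{omega} and the definitions,
\begin{equation}\label{q}
q^V(x)=\langle u,Vh\rangle=\langle u^V,Vw\rangle=\int_0^\infty e^{-s}\|\psi_s-\psi_s^V\|_1\,ds .
\end{equation}
As $V\to\infty$ it increases to a limit $q(x)\le1$.

\begin{lemma}\label{l:barrier}
Let $y\in B_r$ and $U=B(y,1)\cap B_r$. If $v\in C(\overline U)$ vanishes on $\partial B_r\cap\overline U$ and $(-\Delta+V+1)v=F$ in $U$, then
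$|v(y)|\le h(y)\big(2n\sup_U|v|+\sup_U|F|\big)$.
\end{lemma}

\begin{proof}
Let $a=\sup|v|$ and $b=\sup|F|$. The function $\Phi=a|\cdot-y|^2+(2na+b)h$ satisfies $(-\Delta+V+1)\Phi\ge b$ in $U$ and $\Phi\ge|v|$ on $\partial U$. Apply the maximum principle.
\end{proof}

For $L\ge4$ set $E_L(y)=e^{-|x-y|/L}$ and $M_L(x)=\int E_L\,dm_{|x|}$. Comparison with the free resolvent gives $(H+1)^{-1}E_L\lesssim E_L$. Lemma \ref{l:barrier} with $V=0$ improves this to $(H+1)^{-1}E_L\lesssim wE_L$. So by \eqref{omega},
\begin{equation}\label{EM}
\langle E_L,\omega\rangle\lesssim M_L(x).
\end{equation}

\begin{lemma}\label{l:local}
Let $|x|=r\ge1$.
\begin{enumerate}
\item[(a)] $m_r(B(x,10))+\int_{B(x,10)}\omega_r\lesssim q(x)$.
\item[(b)] For $0<\delta\le1$,
\[
|K\cap B_r\cap B(x,\delta)|\lesssim\delta^nq(x),\qquad\delta^2|K\cap B_{r-\delta}\cap B(x,2)|^{\frac{n-1}n}\lesssim q(x).
\]
\item[(c)] If $|x-y|\le5$ and $r'\ge1$, then $m_{r'}(B(y,1))\lesssim\min\big(1,(r'-r)_++q(x)\big)$. If in addition $r\ge|y|+2$, then $m_{r'}(B(y,1))\lesssim q(x)$.
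\end{enumerate}
\end{lemma}

\begin{proof}
(a) This is a quantitative Hopf lemma, as in \cite{BC}. The first term is bounded by \eqref{q}, since $u\gtrsim w$ on $B(x,10)$. Let $v=(H+1)^{-1}\1_{B(x,10)}$. Then $v\le w\lesssim u$ on $\overline B(x,10)$, so $v\lesssim u$ on $B_r$ by the maximum principle. Hence $\int_{B(x,10)}\omega=\langle v,Vh\rangle\lesssim q(x)$.

(b) Let $\chi$ be a cutoff between $B(x,2)$ and $B(x,3)$. By \eqref{omega}, $\omega\le w\le1$ and (a),
\[
\int\chi(|\nabla\omega|^2+\omega^2)=\int\chi\,\omega Vh+\frac12\int\omega^2\Delta\chi\lesssim q(x).
\]
Since $\int Vh^2\le|B_r|$, the limit $\omega_\infty$ of $\omega$ as $V\to\infty$ equals $w$ a.e.\ on $K$. So $\nabla\omega_\infty=\nabla w$ a.e.\ on $K$, and $\|\omega_\infty\|^2_{H^1(B(x,2))}\lesssim q(x)$. By \eqref{w} this gives the first estimate for $\delta=1$. With the embedding $H^1\subset L^{2n/(n-1)}$ it also gives the second.

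For the first estimate with $\delta<1$, apply the case $\delta=1$ to the set $\O/\delta$ and the point $x/\delta$. By \eqref{q} and scaling, the corresponding $q$ is the limit of
\[
\int_0^\infty e^{-s/\delta^2}\big\langle\psi^V_s,V\,\delta w_{r/\delta}(\cdot/\delta)\big\rangle\,ds .
\]
This is $\lesssim q^V(x)$, because $\delta w_{r/\delta}(\cdot/\delta)\lesssim w_r$.

(c) Let $\chi$ be a cutoff between $B(y,1)$ and $B(y,2)$. By \eqref{omega} and \eqref{w},
\[
m_{r'}(B(y,1))\le\big\langle(-\Delta+1)(\chi w_{r'}),\omega_{r'}\big\rangle\lesssim\int_{B(y,2)}\omega_{r'}\lesssim1 .
\]
By monotonicity we may assume that $r'\ge r$. Then $\omega_{r'}\le\omega_r+r'-r$, and (a) gives the first claim. If $r\ge|y|+2$, then on $B(y,1)$ we have $w_{r'}\le1\lesssim w_r$, and $h_{r'}\le(2n+1)h_r$ by Lemma \ref{l:barrier}. So $m_{r'}\lesssim m_r$ there, and (a) applies.
\end{proof}

We can now compare $q$ with the heat kernel in both directions.

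\begin{theorem}\label{t:point}
Let $|x|\ge1$, $\Re z\ge5$ and $\tau\ge4$. Then
\begin{align}
|S(x,z)-S^V(x,z)|&\lesssim q(x)+|z|\,M_{4|z|}(x),\label{pU}\\
q^V(x)&\le C_\tau\big(S(x,\tau)-S^V(x,\tau)\big)+Ce^{-\tau/8}M_8(x),\label{pL}
\end{align}
where $C$ depends only on $n$, and $C_\tau$ is bounded for bounded $\tau$.
\end{theorem}

\begin{proof}
We first bound $\psi^V_\zeta$ by Davies' method \cite{Da}. Differentiating $\int e^{2\kappa|x-y|}|e^{-s\zeta H_V}f|^2dy$ in $s$ shows that $e^{-\zeta H_V}$ has norm at most $\exp(\kappa^2|\zeta|^2/\Re\zeta)$ on $L^2(e^{2\kappa|x-y|}dy)$. Take $\kappa=1/(4|z|)$ and write $\psi^V_\zeta=e^{-H_V/8}e^{-(\zeta-1/4)H_V}\psi^V_{1/8}$. By \eqref{up} and the Gaussian bound for $p^V_{1/8}$, we get $|\psi^V_\zeta|\lesssim E_{4|z|}$ for $\Re\zeta\ge1/2$ and $|\zeta|\le2|z|$. Since $H_V\psi^V_\zeta=-\partial_\zeta\psi^V_\zeta$, Cauchy's formula gives
\begin{equation}\label{cx}
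|\psi^V_\zeta|+|(H_V+1)\psi^V_\zeta|\lesssim E_{4|z|}\le1\qquad\text{for }\Re\zeta\ge1,\ |\zeta|\le|z|.
\end{equation}
This holds also for $V=0$.

By \eqref{q} there is $s\in[1,2]$ with $\|\psi_s-\psi^V_s\|_1\lesssim q(x)$. Consider $G(\zeta)=\langle\psi^V_{z-\zeta},\psi_\zeta\rangle$ on the segment from $s$ to $z-s$. By \eqref{cx},
\[
|G(s)-S^V(x,z)|+|G(z-s)-S(x,z)|\lesssim q(x).
\]
The symmetric operator $W=(H+1)^{-1}-(H_V+1)^{-1}$ has a nonnegative kernel, and $W1=\omega$. Since
\[
G'(\zeta)=\big\langle(H_V+1)\psi^V_{z-\zeta},\,W(H+1)\psi_\zeta\big\rangle,
\]
we get $|G'|\lesssim\langle\omega,E_{4|z|}\rangle$. Now \eqref{pU} follows from \eqref{EM}.

For \eqref{pL}, write $q^V(x)=\int_0^\infty\int e^{-s}\psi^V_sVw\,dy\,ds$ and cover the domain by three parts. By Duhamel's formula,
\[
S(x,\tau)-S^V(x,\tau)=\int_0^\tau\langle\psi^V_s,V\psi_{\tau-s}\rangle\,ds .
\]
So by \eqref{low} the part where $s\le\tau/2$ and $|x-y|\le\tau$ is at most $C_\tau(S-S^V)$. For $|x-y|>\tau$, Lemma \ref{l:barrier} gives $u^V(y)\lesssim h(y)e^{-|x-y|/4}$, so this part is $\lesssim e^{-\tau/8}M_8(x)$. By \eqref{omega}, the part where $s>\tau/2$ equals $e^{-\tau/2}\langle\psi^V_{\tau/2},\omega\rangle$. Since $\psi_{\tau/2}\lesssim e^{\tau/64}E_8$ by \eqref{up}, it is $\lesssim e^{-\tau/8}M_8(x)$ by \eqref{EM}.
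\end{proof}

We shall also need to know that $S^V$ is small where $\O$ is thin. For $\tau\ge4$ and $s\le1$ we have $S^V(x,\tau)=\langle\psi^V_s,\psi^V_{\tau-s}\rangle\lesssim\|\psi^V_s\|_1$. As $V\to\infty$, $\int V(\psi^V_s)^2$ stays bounded, so $\psi^V_s\to0$ a.e.\ on $K$. By \eqref{up}, the decreasing limit $S^\infty$ of $S^V$ therefore satisfies
\begin{equation}\label{thin}
S^\infty(x,\tau)\lesssim s^{-\frac{n+1}2}|\O\cap B(x,\delta)|+s^{-\frac12}e^{-\delta^2/16s}\qquad\text{for }0<s\le1,\ \delta>0 .
\end{equation}
In particular $S^\infty(x,\tau)=0$ for $x\notin\overline\O$.

\section{Control at large distances}\label{s:far}

In this section and the next, $\O$ is admissible and $|\O|=|B_R|$ with $R\ge64$. The \emph{excess} of $\O$ is
\[
\E=\alpha+\int_{\O\sm B_1}q(x)\,dx,\qquad\text{where}\quad\alpha=\int_{\O\triangle B_R}\Big|\frac1{\max(|x|,1)}-\frac1R\Big|\,dx .
\]
The term $\alpha$ is a truncated form of the asymmetry of Fusco and Julin \cite{FJ}. Notice that $|K\cap B_8|\lesssim\alpha$.

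The term $M_L(x)$ sees parts of $K$ that $q(x)$ barely feels. We show that after integration in $x$ it is still controlled by $\E$, with a loss that is polynomial in $L$. We start with a statement about measure. Call $(x,y)$ an \emph{inverted pair} if $x\in\O$, $y\in K$ and $|y|<|x|$. Let $J(\ell)$ be the measure of the set of inverted pairs with $|x-y|<\ell$, and $J^*(\ell)$ the measure of those which also satisfy $|y|\ge|x|/2$.

\begin{lemma}\label{l:pairs}
We have $J^*(\ell)\lesssim\ell^n\max(\ell,1)\,\E$ for $\ell>0$, and $J(\ell)\lesssim\ell^{2n}\E$ for $\ell\ge1$.
\end{lemma}

\begin{proof}
For $\ell\le1$ we have $J(\ell)\lesssim\ell^n\E$ by Lemma \ref{l:local}(b), since the pairs with $x\in B_1$ contribute at most $C\ell^n|K\cap B_1|$.

Let $\ell\ge1$ and $p=\lceil5\ell\rceil$. Write an inverted pair as $x=r\theta$, $y=(r-a)\exp_\theta v$, with $v$ tangent to $\Sp$ at $\theta$ and $|v|<\pi$. Then $a+r|v|\le(1+\pi)|x-y|$, and
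\[
dx\,dy=\big(r(r-a)\big)^{n-1}\Big(\frac{\sin|v|}{|v|}\Big)^{n-2}dr\,da\,d\theta\,dv .
\]
Set $x_i=(r-ia/p)\exp_\theta(iv/p)$ for $0\le i\le p$. If $|x-y|<\ell$, consecutive points are at distance less than $1$, and one of the pairs $(x_i,x_{i+1})$ is inverted.

The map $(x,y)\mapsto(x_i,x_{i+1})$ is injective. It divides $dr\,da\,d\theta\,dv$ by $p^n$, because the geodesic flow preserves $d\theta\,dv$. Moreover $|v|/p\le\pi/2$, $r-a\le|x_{i+1}|$ and $r\le p|x_i|$. Hence $dx\,dy\lesssim p^{2n-1}dx_i\,dx_{i+1}$. If $|y|\ge|x|/2$, then $r\le2|x_i|$ and the factor is only $p^n$. Summing over $i$ gives $J(\ell)\lesssim p^{2n}J(1)$ and $J^*(\ell)\lesssim p^{n+1}J(1)$.
\end{proof}

\begin{proposition}\label{p:far}
For $L\ge4$ and every $V$, $\ \int_{\O\sm B_1}M_L(x)\,dx\lesssim L^{3n}\E$.
\end{proposition}

\begin{proof}
For $y\in\R^n$ set $c_y(r)=m_r(B(y,1))$ and $X_y=\int_{\O\cap B(y,5)\sm B_1}q$. Let $J_y$ be the measure of the set of inverted pairs in $B(y,L)\times B(y,5)$. We claim that for all $L\ge1$,
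\begin{equation}\label{claim}
\int_{\O\cap B(y,L)\sm B_1}c_y(|x|)\,dx\lesssim L^n\big(X_y+J_y+\1_{\{|y|\le3\}}\,\alpha\big).
\end{equation}
Since $\int J_y\,dy\lesssim J(L+5)$, integrating in $y$ and using Lemma \ref{l:pairs} gives
\[
\int_{\O\sm B_1}m_{|x|}(B(x,L-1))\,dx\lesssim L^{3n}\E .
\]
The proposition follows, because $M_L(x)=L^{-1}\int_0^\infty m_{|x|}(B(x,s))e^{-s/L}ds$.

If $|y|\le3$, we average Lemma \ref{l:local}(c) over the points of $B(y,5)\sm B_{|y|+2}$, using $c_y\lesssim1$ at the points of $K$. This gives $c_y(r)\lesssim X_y+|K\cap B_8|$ for all $r$, and \eqref{claim} holds.

Now let $|y|>3$. For $s\in I=[|y|-2,|y|+3]$ the cap $\partial B_s\cap B(y,5)$ has area comparable to $1$. Call $s\in I$ \emph{good} if at least half of this cap lies in $\O$, and \emph{bad} otherwise. For good $s$ let $\bar q(s)$ be the mean of $q$ over the part of the cap in $\O$. Let $\beta(r)$ be the measure of the set of bad $s<r$. Then $\beta(r)\lesssim|K\cap B(y,5)\cap B_r|$, so
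\begin{equation}\label{gb}
\int_{\rm good}\bar q(s)\,ds\lesssim X_y,\qquad\int_{\O\cap B(y,L)}\beta(|x|)\,dx\lesssim J_y .
\end{equation}
Every sphere meets $B(y,L)$ in a set of area $\lesssim L^{n-1}$, and $c_y(r)=0$ for $r\le|y|-1$. There are three remaining cases for $r=|x|$, and we use Lemma \ref{l:local}(c) in each.

If $r$ is good, then $c_y(r)\lesssim\bar q(r)$. These $x$ contribute $\lesssim L^{n-1}X_y$.

If $r>|y|+3$, then either $\beta(r)\ge1/2$, or there is a good $s\ge|y|+2$ with $\bar q(s)\lesssim X_y$. In both cases $c_y(r)\lesssim\beta(r)+X_y$. These $x$ contribute $\lesssim J_y+L^nX_y$.

Finally let $r\ge|y|-1$ be bad. Take any $b>X_y^{1/2}$. If $\beta(r)+b\le1$, then $[r-\beta(r)-b,r]\subset I$ contains a set of good radii of measure at least $b$, and for one of them $\bar q(s)\lesssim X_y/b\le b$. Hence $c_y(r)\lesssim\beta(r)+b$, which is also true when $\beta(r)+b>1$. Thus $c_y(r)\lesssim\beta(r)+X_y^{1/2}$.

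Let $\mu$ be the measure of the set of $x\in\O\cap B(y,L)$ with $|x|$ bad. For every $b>0$, the part of this set where $\beta(|x|)\le b$ has measure $\lesssim L^{n-1}b$. Choosing $b$ so that this is at most $\mu/2$, we deduce from \eqref{gb} that $\mu^2\lesssim L^{n-1}J_y$. So the bad radii contribute $\lesssim J_y+\mu X_y^{1/2}\lesssim L^{n-1}J_y+X_y$. This proves \eqref{claim}.
\end{proof}

\section{A Hadamard formula for the heat deficit}\label{s:had}

In this section we compare the excess with the deficit
\[
D(z)=Z(B_R,z)-Z(\O,z).
\]
Luttinger's inequality, applied to small open neighborhoods of $\overline\O$, gives $D(\tau)\ge0$ for $\tau>0$. We use Hadamard's formula
\begin{equation}\label{had}
\frac d{dr}\operatorname{Tr}e^{-zH_V}=z\int_{\partial B_r}S^V(x,z)\,d\mathcal H^{n-1}(x),
\end{equation}
which follows by rescaling $H_V$ to the unit ball and applying the Rellich--Pohozaev identity. For real $z$, integrating \eqref{had} amounts to sorting Brownian loops by their outermost point, as in the bubble decomposition of Lawler and Werner \cite{LW}.

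By symmetry $P(r,z)=zS(x,z)$ depends only on $r=|x|$ and $z$.

\begin{lemma}\label{l:P}
For $r\ge1$ and $\Re z\ge1$ we have $|\partial_rP(r,z)|\lesssim|z|^3r^{-2}$, and $P(r,z)\to(4\pi z)^{-n/2}$ as $r\to\infty$.
\end{lemma}

\begin{proof}
The counting function of the unit ball is its Weyl term plus a remainder $N_1$ with $|N_1(\lambda)|\lesssim\lambda^{(n-1)/2}$ for all $\lambda>0$ \cite{Se}. Therefore
\[
Z(B_r,z)=|B_r|(4\pi z)^{-n/2}+\Theta(r),\qquad\Theta(r)=\frac z{r^2}\int_0^\infty e^{-z\lambda/r^2}N_1(\lambda)\,d\lambda .
\]
Differentiating under the integral gives $|(r\partial_r)^k\Theta|\lesssim|z|^3r^{n-1}$ for $k\le2$. It remains to note that $P=\partial_rZ(B_r,z)/(|\Sp|r^{n-1})$ by \eqref{had}.
\end{proof}

Integrate \eqref{had} from $\rho\in[1,R]$ to the radius of a ball that contains $\overline\O$, and let $V\to\infty$. For $\Re z\ge5$ the points of $K$ drop out, by \eqref{thin} and $|S^V(x,z)|\le S^V(x,\Re z)\le S(x,\Re z)$. Subtract the result from the formula for $B_R$. Since $\int_{|x|>\rho}(\1_{B_R}-\1_\O)=-|K\cap B_\rho|$, we obtain
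\begin{equation}\label{id}
\begin{aligned}
D(z)={}&Z(B_\rho,z)-Z(\O\cap B_\rho,z)+\lim_{V\to\infty}\int_{\O\sm B_\rho}z\,(S-S^V)(x,z)\,dx\\
&-P(R,z)|K\cap B_\rho|+\int_{|x|>\rho}(\1_{B_R}-\1_\O)\big(P(|x|,z)-P(R,z)\big)\,dx .
\end{aligned}
\end{equation}
For real $z$, both the difference of traces and the integrand on the first line are nonnegative.

\begin{theorem}\label{t:deficit}
There is $\tau_0=\tau_0(n)\ge10$ such that
\begin{align}
|D(z)|&\lesssim|z|^{3n+2}\,\E&&\text{for }\Re z\ge5,\label{U}\\
\E&\le C_\tau\big(D(\tau)+\alpha\big)&&\text{for }\tau\ge\tau_0,\label{L}
\end{align}
where $C_\tau$ is bounded for bounded $\tau$. The constants do not depend on $R$.
\end{theorem}

\begin{proof}
Take $\rho=1$ in \eqref{id}. The second line is $O(|z|^3\alpha)$ by Lemma \ref{l:P}. The limit is $O(|z|^{3n+2}\E)$ by \eqref{pU} and Proposition \ref{p:far}.

For the difference of traces, let $\lambda_j\le\lambda_j^V$ be the eigenvalues of $H$ and $H_V$ on $B_1$. For $1\le s\le2$,
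\[
\sum_j|e^{-z\lambda_j}-e^{-z\lambda_j^V}|\le|z|\sum_j(e^{-2s\lambda_j}-e^{-2s\lambda^V_j})=|z|\iint\big(p_s^2-(p_s^V)^2\big)\lesssim|z|\iint(p_s-p^V_s).
\]
Averaging in $s$ bounds this by $C|z|\int\omega_1$. By \eqref{omega}, $\int\omega_1=m_1(B_1)$. We saw in the proof of Proposition \ref{p:far}, with $y=0$, that $m_1(B_1)\lesssim\E$. This proves \eqref{U}.

Next integrate \eqref{pL} over $\O\sm B_1$, apply Proposition \ref{p:far}, and let $V\to\infty$. By \eqref{id},
\[
\int_{\O\sm B_1}q\le C_\tau\big(D(\tau)+\alpha\big)+Ce^{-\tau/8}\E .
\]
Since $\E<\infty$ and $C$ depends only on $n$, the last term is absorbed for large $\tau$.
\end{proof}

\section{Optimality of the ball for Riesz means}\label{s:opt}

We return to sets with $|\O|=|B|$, and write
\[
A(\O)=\min_{v\in\R^n}|\O\triangle(B+v)|,\qquad\D(f)=\sum_jf(\lambda_j(B))-\sum_jf(\lambda_j(\O)).
\]
Set $N=3n+4$, and for $f\in C^N([0,\infty))$ let $\|f\|=\max_{k\le N}\sup_{x\ge0}e^{3x/4}|f^{(k)}(x)|$. We use here Theorem \ref{t:lut}, which says that the term $\alpha$ in \eqref{L} can be dropped after a translation.

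\begin{proposition}\label{p:compare}
Let $T>0$. There is $C_T$ such that, for $0<t\le T$ and admissible $\O$ with $|\O|=|B|$,
\[
|\D(f(t\,\cdot))|\le C_T\|f\|\,\D(e^{-t\,\cdot})\qquad\text{and}\qquad t^{-\frac{n-1}2}A(\O)^2\le C_T\,\D(e^{-t\,\cdot}).
\]
\end{proposition}

\begin{proof}
Let $R=\max(64,\sqrt{\tau_0/t})$ and $\tau=tR^2$, so that $\tau_0\le\tau\le\max(\tau_0,64^2T)$. The deficit of $R\O$ satisfies $D(\tau\zeta)=\D(e^{-t\zeta\,\cdot})$ and is invariant under translations. The second estimate is part of Theorem \ref{t:lut}. That theorem and Theorem \ref{t:deficit} also give
\[
|D(\tau(\tfrac12+i\xi))|\le C_T(1+|\xi|)^{3n+2}D(\tau)\qquad\text{for }\xi\in\R .
\]
Extend $e^{x/2}f(x)$ to $\R$ with $W^{N,1}$ norm $\lesssim\|f\|$. By Fourier inversion, $f(x)=\int g(\xi)e^{-(1/2+i\xi)x}d\xi$ for $x\ge0$, with $|g(\xi)|\lesssim\|f\|(1+|\xi|)^{-N}$. Then $\D(f(t\,\cdot))=\int g(\xi)D(\tau(\frac12+i\xi))\,d\xi$, and the first estimate follows.
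\end{proof}

\begin{theorem}\label{t:main}
For $n\ge2$ there are $\gamma_n<\infty$ and $c_n>0$ with the following property. If $\gamma\ge\gamma_n$, $\lambda>0$, and $\O\subset\R^n$ is open with $|\O|=|B|$, then
\begin{equation}\label{quant}
\RM_\gamma(B,\lambda)-\RM_\gamma(\O,\lambda)\ge c_n\Big(\frac\lambda\gamma\Big)^{\frac{n-1}2}\big(\lambda-\lambda_1(B)\big)_+^\gamma\,A(\O)^2 .
\end{equation}
When $\lambda>\lambda_1(B)$, the left side vanishes only if $\O$ is a ball up to a set of capacity zero.
\end{theorem}

\begin{proof}
Exhaust $\O$ by smooth bounded open sets and rescale them to volume $|B|$. Eigenvalues and asymmetries converge, so it is enough to prove \eqref{quant} for smooth bounded $\O$. Set $\lambda_*=\lambda_1(B)$ and $\delta=\lambda_1(\O)-\lambda_*\ge0$. If $\lambda\le\lambda_*$ both sides vanish, so let $\lambda>\lambda_*$ and set $t=\gamma/(\lambda-\lambda_*)$.

Let $f_\gamma(x)=(1-x/\gamma)_+^\gamma$ with $\gamma\ge8N$. For $x\ge0$ and $k\le N$ we have $|f_\gamma^{(k)}(x)|\le e^{-7x/8}$, and these derivatives converge locally uniformly to those of $e^{-x}$. Hence
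\begin{equation}\label{conv}
\|f_\gamma-e^{-\cdot}\|\to0\qquad\text{as }\gamma\to\infty .
\end{equation}

We first treat large $t$ by isolating the ground state, as Kalaj \cite{Ka} does for the heat trace. Theorems 1.1 and 1.3 of \cite{BLNP} imply that, if $\delta\le1$, then $|\lambda_k(\O)-\lambda_k(B)|\le C_k\delta^{1/2}$ and
\[
\Big|\sum_{j\,:\,\lambda_j(B)=\lambda_k(B)}\big(\lambda_j(\O)-\lambda_j(B)\big)\Big|\le C_k\delta
\]
for each $k$. Since $\lambda_j(\O)\gtrsim j^{2/n}$, Taylor's formula gives $|\D(g)|\le C_g\delta$ for every smooth $g$ with bounded support. Choose such a $g$ with $C_1\|e^{-\cdot}-g\|\le1/2$, where $C_1$ comes from Proposition \ref{p:compare}. Then $\D(e^{-\cdot})\le2|\D(g)|$. As $\D(e^{-\cdot})\le Z(B,1)$ in any case, we get
\begin{equation}\label{gap}
A(\O)^2\lesssim\D(e^{-\cdot})\lesssim\min(\delta,1).
\end{equation}

By the Krahn--Szeg\H o inequality \cite{He}, both $\lambda_2(\O)$ and $\lambda_2(B)$ are at least $2^{2/n}\lambda_*=:\lambda_*+2b$. Fix a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $[0,\lambda_*+b]$ and to $0$ on $[\lambda_*+2b,\infty)$. Let
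\[
f(x)=f_\gamma(t(x-\lambda_*))=(\lambda-\lambda_*)^{-\gamma}(\lambda-x)_+^\gamma .
\]
For $t\ge2$ we have
\[
\D(\chi f)\ge1-e^{-t\delta}\ge\tfrac12\min(\delta,1),\qquad\|(1-\chi)f\|\lesssim t^Ne^{-tb/2}.
\]
By Proposition \ref{p:compare} at time $1$ and \eqref{gap}, there is $T=T(n)$ such that $\D(f)\ge\frac14\min(\delta,1)\gtrsim A(\O)^2$ for $t\ge T$. In this range $\lambda/\gamma\le\lambda_*+1$, so \eqref{quant} holds.

Now let $t\le T$. Then $s=\gamma/\lambda\le T$. By \eqref{conv} we can choose $\gamma_n\ge8N$ so that $C_T\|f_\gamma-e^{-\cdot}\|\le1/2$ for $\gamma\ge\gamma_n$. Proposition \ref{p:compare} gives
\[
\RM_\gamma(B,\lambda)-\RM_\gamma(\O,\lambda)=\lambda^\gamma\D(f_\gamma(s\,\cdot))\ge\tfrac12\lambda^\gamma\D(e^{-s\,\cdot})\gtrsim\lambda^\gamma s^{-\frac{n-1}2}A(\O)^2,
\]
and \eqref{quant} holds again.

In the case of equality $A(\O)=0$, so the open set $\O$ lies in a translate of $B$. Then $\lambda_j(\O)\ge\lambda_j(B)$ for all $j$, and equality forces $\lambda_1(\O)=\lambda_1(B)$. We conclude by the equality case of the Faber--Krahn inequality.
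\end{proof}

\section{Consequences and the range of exponents}\label{s:cons}

In this section we record two consequences of Theorem \ref{t:main} and show that $\gamma_n\ge2$. Let $L_{\gamma,d}=(4\pi)^{-d/2}\Gamma(\gamma+1)/\Gamma(\gamma+1+d/2)$.

\begin{corollary}
For $\gamma\ge\gamma_n$, the supremum in \eqref{problem} equals
\[
L_{\gamma,n}|B|\lambda^{\gamma+\frac n2}-\tfrac14L_{\gamma,n-1}\mathcal H^{n-1}(\partial B)\lambda^{\gamma+\frac{n-1}2}+o(\lambda^{\gamma+\frac{n-1}2})\qquad\text{as }\lambda\to\infty .
\]
Sets that attain it up to $o(\lambda^{\gamma+(n-1)/2})$ converge in measure to a ball, after translation.
\end{corollary}

\begin{proof}
Combine \eqref{quant} with the two-term Weyl law for the ball \cite{FL1}.
\end{proof}

\begin{corollary}
Let $k\ge\gamma_n+1$ be an integer. If $f\in C^k(0,\infty)$ tends to $0$ at infinity and $(-1)^if^{(i)}\ge0$ for $0\le i\le k$, then the ball maximizes $\sum_jf(\lambda_j(\O))$ among open sets of any given volume.
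\end{corollary}

\begin{proof}
The hypothesis is invariant under scaling, and Taylor's formula gives
\[
f(x)=\frac1{(k-1)!}\int_0^\infty(\lambda-x)_+^{k-1}|f^{(k)}(\lambda)|\,d\lambda.\qedhere
\]
\end{proof}

An example is $f(x)=\log(1+be^{-tx})$ with $t>0$ and $0<b\le2^{-k}$, as one sees from its alternating series. Thus, at small fugacity and any temperature, the ball maximizes the grand partition function of an ideal Fermi gas.

\begin{proposition}\label{p:fail}
If $0\le\gamma<2$, the ball is not a maximizer in \eqref{problem} for $\lambda=\lambda_2(B)$.
\end{proposition}

\begin{proof}
We use the familiar splitting of a multiple eigenvalue. Let $\O_s=\operatorname{diag}(e^s,e^{-s},1,\dots,1)B$. The function $\lambda_1(\O_s)$ is smooth and even in $s$, so it equals $\lambda_1(B)+O(s^2)$. Let $\phi$ be the second eigenfunction of $B$ that is odd in $x_1$. By Rellich's identity, $\int(\partial_i\phi)^2$ is proportional to $\int_{\Sp}\theta_i^2\theta_1^2$, so it is larger for $i=1$ than for $i=2$. Transplanting $\phi$ to $\O_s$ gives $\lambda_2(\O_s)\le\lambda-cs$ for small $s>0$. Hence $\RM_\gamma(\O_s,\lambda)-\RM_\gamma(B,\lambda)\ge(cs)^\gamma-Cs^2>0$.
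\end{proof}

\section{A quantified version of Luttinger's inequality}\label{s:lut}

It remains to prove the stability estimate used in Section \ref{s:opt}. Throughout this section $\O$ is admissible, $|\O|=|B|$, $R\ge64$ and $\tau_0\le\tau\le\tau_1$. Constants may depend on $n$ and $\tau_1$. With $D$ and $\alpha$ computed for $R\O$, set
\[
\dd=R^{1-n}D(\tau),\qquad\sa=R^{1-n}\alpha=\int_{\O\triangle B}\Big|\frac1{\max(|x|,1/R)}-1\Big|\,dx,\qquad\eps=|\O\triangle B| .
\]

\begin{theorem}\label{t:lut}
If $\O$ is translated so that $\eps=A(\O)$, then $\sa+A(\O)^2\lesssim\dd$.
\end{theorem}

We first bound $\sa$ by $\dd+\eps^2$. This allows a non-homogeneous blow-up, in the manner of \cite{AC} and \cite[Section 9]{DET}, of sets whose deficit is too small. We then show, using only polarization, that every limit is a translation.

By Lemma \ref{l:pairs} and \eqref{L}, for $\ell>0$ the inverted pairs of $\O$ satisfy
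\begin{equation}\label{inv}
\big|\{(x,y)\text{ inverted}\,;\ |x-y|<\ell,\ |y|\ge|x|/2\}\big|\lesssim\ell^n\max(\ell,1/R)(\dd+\sa).
\end{equation}
For $0<\eta<1/8$ let $I=(1-\eta,1+\eta)$, and for $\theta,\theta'\in\Sp$ set
\begin{align*}
\iota(\theta,\theta')&=|\{(r,r')\in I^2\,;\ r'<r,\ r\theta\in\O,\ r'\theta'\in K\}|,\\
\xi(\theta,\theta')&=|\{r\in I\,;\ \1_\O(r\theta)\ne\1_\O(r\theta')\}| .
\end{align*}
Taking both $r$ and $r'$ in $\{r\,;\,r\theta\in\O,\ r\theta'\in K\}$, and then exchanging $\theta$ and $\theta'$, we see that $\xi^2\lesssim\iota(\theta,\theta')+\iota(\theta',\theta)$. Let $[F]$ be the integral in $\theta$ of the mean of $F(\theta,\theta')$ over the cap $|\theta'-\theta|<\eta$. Then \eqref{inv} with $\ell=4\eta$ gives
\begin{equation}\label{cap}
[\iota]+[\xi^2]\lesssim\eta\,(\dd+\sa).
\end{equation}

\begin{lemma}\label{l:nash}
There is $\eps_0>0$ such that $\sa\lesssim\dd+\eps^2$ whenever $\eps\le\eps_0$.
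\end{lemma}

\begin{proof}
\emph{Step 1: the origin.} Let $\sa'=\int_{\O\triangle B}\min(||x|-1|,1)\,dx$. We claim that $\sa\lesssim\dd+\sa'$. In this step only, $\O$ and $K$ stand for the sets dilated by $R$. Let $p$ be the heat kernel of $B_\rho$, where $R/4\le\rho\le R/2$. Since $Z(\O\cap B_\rho,\tau)\le\iint_{\O\times\O}p_{\tau/2}^2$,
\[
Z(B_\rho,\tau)-Z(\O\cap B_\rho,\tau)\ge\int_{K\cap B_\rho}p_\tau(x,x)\,dx+\iint_{\O\times K}p_{\tau/2}^2 .
\]
The Gaussian tail of the Brownian bridge and Lemma \ref{l:P} give $p_\tau(x,x)\ge P(R,\tau)-C/R-Ce^{|x|-\rho}$. Let $Q$ be the measure of the set of pairs in $(\O\cap B_{R/8})\times(K\cap B_{R/8})$ at distance less than $2$. For such pairs $p_{\tau/2}\gtrsim1$. Inserting this in \eqref{id} and averaging over $\rho$, we get $Q\lesssim R^{n-1}(\dd+\sa')$.

Let $g$ be the convolution of $\1_K$ with a mollifier supported in $B_1$. Then $|\nabla g(x)|\lesssim|K\cap B(x,1)|\,|\O\cap B(x,1)|$. Hardy's inequality in $W^{1,1}(B_{R/10})$ gives
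\[
\int_{K\cap B_{R/16}}\frac{dx}{\max(|x|,1)}\lesssim\int_{B_{R/10}}\frac g{|x|}\lesssim\int_{B_{R/10}}\Big(|\nabla g|+\frac gR\Big)\lesssim Q+R^{n-1}\sa' .
\]
The rest of $\alpha$ is $\lesssim R^{n-1}\sa'$, so the claim follows.

\emph{Step 2: the shell.} Let $\sa_\eta$ be the part of $\sa'$ that comes from $|x|\in I$, and let $b(\theta)=|\{r\in I\,;\,r\theta\in\O\triangle B\}|$. Since $|b(\theta)-b(\theta')|\le\xi$ and $\|b\|_1\lesssim\eps$, we have $\|b\|_2^2\lesssim[\xi^2]+C_\eta\eps^2$. View $|r-1|$ as the measure of the set of $r'$ between $1$ and $r$, and distinguish whether or not $r'\theta'\in\O\triangle B$. This gives
\[
\int_I|r-1|\,\1_{\O\triangle B}(r\theta)\,dr\le\iota(\theta,\theta')+\iota(\theta',\theta)+b(\theta)b(\theta').
\]
So $\sa_\eta\lesssim\eta(\dd+\sa)+C_\eta\eps^2$ by \eqref{cap}. With $v_-=|K\cap B_{1-\eta}|$ and $v_+=|\O\sm B_{1+\eta}|$, Step 1 yields
\begin{equation}\label{pre}
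\sa\lesssim\dd+\eta\,\sa+v_-+v_++C_\eta\eps^2 .
\end{equation}

\emph{Step 3: large $R$.} Apply \eqref{inv} with $\ell=\eta/2$, and suppose that $\eps$ is small compared with $\eta^n$. Each $x\in\O\sm B_{1+\eta}$ then forms pairs counted in \eqref{inv} with a set of $y$ of measure $\gtrsim\eta^n$. Likewise each $y\in K\cap B_{1-\eta}\sm B_\eta$ does so with a set of $x$ of measure $\gtrsim\eta^n$. Also $|K\cap B_\eta|\lesssim\max(\eta,1/R)\,\sa$ by the definition of $\sa$. Thus $v_-+v_+\lesssim\max(\eta,1/R)(\dd+\sa)$. Taking $\eta$ small in \eqref{pre} proves the lemma for $R\ge R_1$, with $R_1=R_1(n,\tau_1)$.

\emph{Step 4: $R\le R_1$.} Constants may now depend on $R_1$, and we choose $\eta$ anew. Let $\kappa=\eta/10$, and cover $B_{(1-\eta)R}$ by $C_\eta$ balls $B(y,\kappa)$ centered in it. To each we associate the ball $U\subset B_R\sm B_1$ of radius $\kappa$ centered on the ray through $y$, at distance $\max(|y|,1)+3\kappa$ from the origin. For $x\in U$ we have $B(y,\kappa)\subset B_{|x|-\kappa}\cap B(x,2)$. If $\eps$ is small, half of $U$ lies in $R\O$. Integrating the second estimate of Lemma \ref{l:local}(b) over $U\cap R\O$, summing, and using \eqref{L}, we find $v_-^{(n-1)/n}\le C_\eta(\dd+\sa)$. Hence
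\[
v_-\le C_\eta\,\eps^{1/n}(\dd+\sa).
\]

For $v_+$ we use \eqref{id} with $\rho=1$ and $z=\tau$. On $R\O\sm B_{(1+\eta)R}$ the two integrands add up to $P(R,\tau)-\tau S^\infty(x,\tau)$. We have $P(R,\tau)\gtrsim1$, since $P$ is positive and $(R,\tau)$ stays in a compact set. By \eqref{thin} with $\delta=\eta$, $\tau S^\infty\le P(R,\tau)/2$ on this set once $\eps$ is small in terms of $\eta$. The other terms of \eqref{id} are nonnegative or $O(\sa_\eta+v_-)$. So $v_+\lesssim\dd+\sa_\eta+v_-$, with a constant independent of $\eta$. We insert these bounds in \eqref{pre}, and choose first $\eta$ and then $\eps_0$ small.
\end{proof}

We now fix parameters $(R_j,\tau_j)$ and positive numbers $\eps_j\to0$.

\begin{defn}
For $\varphi\in L^1(\Sp)$ let $B_j[\varphi]=\{r\theta\,;\,r\ge0,\ r^n<1+n\eps_j\varphi(\theta)\}$. A sequence of sets $\O_j$ has \emph{profile} $\varphi$ if $|\O_j\triangle B_j[\varphi]|=o(\eps_j)$.
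\end{defn}

Notice that $\eps_j^{-1}|B_j[\varphi]\triangle B_j[\varphi']|$ is at most $\|\varphi-\varphi'\|_1$ and converges to it.

\begin{lemma}\label{l:profile}
Suppose that $|\O_j\triangle B|=O(\eps_j)$ and $\dd(\O_j)=o(\eps_j^2)$. Then a subsequence has a profile. Any profile $\varphi$ has mean zero and satisfies
\begin{equation}\label{RH}
\|\varphi\|_2\le C\|\varphi\|_1,\qquad C=C(n,\tau_1).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{l:nash}, $\sa(\O_j)=O(\eps_j^2)$. Fix $\eta$. Define $f_j(\theta)$ so that the section $\{r\in I\,;\,r\theta\in\O_j\}$ has the same length as $(1-\eta,1+f_j(\theta))$. Let $g_j(\theta)$ be the length of the part of the section above $1+f_j(\theta)$, which is also the length of its gaps below this level. In the direction $\theta'$, the gaps below this level have length at least $g_j(\theta)-\xi$. So $g_j(g_j-\xi)\le\iota$, and hence $g_j^2\le2\iota+\xi^2$. Also $|f_j(\theta)-f_j(\theta')|\le\xi$.

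Let $\bar f_j$ be the mean of $f_j$ over caps of radius $\eta$. The part of $\O_j\triangle B$ outside the shell has measure $\lesssim\sa/\eta=o(\eps_j)$. So by \eqref{cap},
\[
\big|\O_j\triangle\{r\theta\,;\,r<1+\bar f_j(\theta)\}\big|\le\big(C'\sqrt\eta+o(1)\big)\eps_j,
\]
with $C'$ independent of $\eta$. Since $\|f_j\|_2^2\lesssim\sa$, the functions $\bar f_j/\eps_j$ are precompact in $C(\Sp)$. Take a diagonal subsequence as $\eta\to0$. The corresponding limits form a Cauchy sequence in $L^1$, whose limit is a profile.

A profile has mean zero because $|\O_j|=|B|$. For every $M$ we have $\int\min(|\varphi|,M)^2\lesssim\liminf\sa(\O_j)/\eps_j^2$, and $|\O_j\triangle B|/\eps_j\to\|\varphi\|_1$. So \eqref{RH} follows from Lemma \ref{l:nash}.
\end{proof}

Let $\Pi$ be a half-space and $\sigma$ the reflection in its boundary. The polarization of $\O$ is
\[
\O^\Pi=\big((\O\cup\sigma\O)\cap\Pi\big)\cup(\O\cap\sigma\O).
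\]
It is admissible and has the same volume, and $Z(\O^\Pi,t)\ge Z(\O,t)$; compare \cite{BSc}. Indeed, by the Feynman--Kac formula $Z(\O,t)$ is the limit of $\operatorname{Tr}(\1_\O e^{t\Delta/m}\1_\O)^m$ as $m=2^k\to\infty$. Decompose functions into their even and odd parts on $\Pi$. Then $e^{t\Delta/m}$ is diagonal with nonnegative kernels. The operator $\1_\O$ has diagonal entries $\frac12(\1_\O+\1_{\sigma\O})$ and off-diagonal entries $\frac12(\1_\O-\1_{\sigma\O})$. Polarization replaces the latter by their absolute value, which cannot decrease the trace.

\begin{proof}[Proof of Theorem \ref{t:lut}]
It is enough to show that $A(\O)^2\lesssim\dd$. Then Lemma \ref{l:nash} applies if $\eps\le\eps_0$, and otherwise $\sa\lesssim1\lesssim\dd$. So suppose that $\dd(\O_j)/A(\O_j)^2\to0$ for some sets $\O_j$ and parameters $(R_j,\tau_j)$.

\emph{Reduction to small asymmetry.} We deform $\O_j$ toward the ball, following an idea of Christ \cite{Ch}. Set $\eps_j=\min(A(\O_j),\dd(\O_j)^{1/4}+1/j)$, so that $\eps_j\to0$ and $\dd(\O_j)=o(\eps_j^2)$. A suitable sequence of successive polarizations of $\O_j$ converges in measure to $B$ \cite{VS}. Each polarization is joined to the identity, continuously in measure, by sliding the half-space in from infinity. Hence finitely many polarizations produce a set of asymmetry exactly $\eps_j$, and they do not increase $\dd$. We may thus assume that $|\O_j\triangle B|=A(\O_j)=\eps_j$. By Lemma \ref{l:profile} we may also assume that $(\O_j)$ has a profile $\varphi_0$.

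Translating the sets by $\eps_jv$ adds $v\cdot\theta$ to a profile. This is clear for continuous profiles and follows in general by density. Hence $\|\varphi_0+v\cdot\theta\|_1\ge1$ for all $v$, and $\varphi_0$ has a nonzero spherical harmonic component of degree at least $2$.

Consider the profiles of all admissible sequences $\O_j'$ with $|\O'_j|=|B|$ and $\dd(\O'_j)\le\dd(\O_j)$. Let $\mathcal C$ be the closure in $L^2(\Sp)$ of the set of their positive multiples. Its elements have mean zero and satisfy \eqref{RH}, and $\mathcal C$ is stable under adding linear functions. We shall find in $\mathcal C$ nonzero functions whose support has arbitrarily small measure, which contradicts \eqref{RH}.

\emph{Folding.} Let $\sigma_e$ be the reflection in $e^\perp$, where $e\in\Sp$. Write $\varphi=\varphi^e+(\theta\cdot e)\mu$, with $\varphi^e$ and $\mu$ even under $\sigma_e$. Reflection in $\{x\cdot e=c\eps_j\}$ changes the profile $\varphi$ into $\varphi\circ\sigma_e+2c\,\theta\cdot e$, that is, it changes $\mu$ into $2c-\mu$. Unions and intersections correspond to maxima and minima of profiles. So the two polarizations across this hyperplane act by
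\[
\mu\mapsto c+|\mu-c|\qquad\text{and}\qquad\mu\mapsto c-|\mu-c| .
\]
These operations are continuous on $L^2$ and $c$ is arbitrary, so they preserve $\mathcal C$.

Apply the first one successively at the levels $c-k\delta,\dots,c-\delta,c$, as in \cite{BSo}. The composition is $1$-Lipschitz, fixes $[c,\infty)$, and maps $[c-k\delta,c]$ into $[c,c+\delta]$. Letting $\delta\to0$ and $k\delta\to\infty$, we see by dominated convergence that $\mu\mapsto\max(\mu,c)$ preserves $\mathcal C$. The same is true of $\mu\mapsto\min(\mu,c)$. Therefore
\begin{equation}\label{fold}
\varphi\in\mathcal C\quad\Longrightarrow\quad\varphi^e\in\mathcal C\ \text{ and }\ \varphi^e+(\theta\cdot e)(\mu-c)_+\in\mathcal C .
\end{equation}

\emph{Averaging.} Powers of a finite product of orthogonal projections converge strongly to the projection onto the intersection of their ranges \cite{Ha}. So by \eqref{fold}, $\mathcal C$ is stable under averaging over any closed subgroup of $O(n)$ generated by reflections.

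Let $\varphi_0=\sum_kY_k$ be the expansion in spherical harmonics. Let $\ell\ge2$ be minimal with $Y_\ell\ne0$, and pick $e$ with $Y_\ell(e)>0$. Subtracting $Y_1$ and averaging over the stabilizer of $e$, we find that $\mathcal C$ contains
\[
\sum_{k\ge\ell}Y_k(e)\,Q_k(\theta\cdot e).
\]
Here $Q_k$ is the zonal polynomial with $Q_k(1)=1$. Recall that $|Q_k|\le1$ on $[-1,1]$ and that $\kappa_k=Q_k'(1)=k(k+n-2)/(n-1)$ is strictly increasing.

Now average $2m$ times, alternately over the stabilizers of $e'$ and of $e$, where $e\cdot e'=1-s/(2m)$. This multiplies the $k$-th term by $Q_k(1-s/(2m))^{2m}$, which tends to $e^{-s\kappa_k}$ as $m\to\infty$. Multiplying by $e^{s\kappa_\ell}$ and letting $s\to\infty$ gives $Q_\ell(\theta\cdot e)\in\mathcal C$.

\emph{The contradiction.} Write $\theta=(\zeta,\theta'')\in\mathbb C\times\R^{n-2}$. Let $G$ be generated by $O(n-2)$ and the reflections $\zeta\mapsto e^{2\pi ik/\ell}\bar\zeta$. The $G$-invariant harmonics of degree $\ell$ are spanned by $\Re\zeta^\ell$ and the harmonic polynomials in $|\zeta|^2$ and $|\theta''|^2$ of that degree. The latter are orthogonal to $\Re\zeta^\ell$. They are multiples of a single $Y$, possibly zero, because harmonicity imposes a two-term recursion on their coefficients.

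On $\Sp$, $Y$ depends only on $|\zeta|$ and has mean zero, so it vanishes at a point where $\zeta$ is real and positive. Choose coordinates so that $e$ is such a point. Since $Q_\ell(\theta\cdot e)$ is a positive multiple of the reproducing kernel at $e$ for harmonics of degree $\ell$, its average over $G$ is a positive multiple of $\Re\zeta^\ell$. Thus $\Re\zeta^\ell\in\mathcal C$.

The function $\Re\zeta^\ell$ is a product of $\ell$ linear forms. If $\theta\cdot e_0$ is one of them, with $|e_0|=1$, then $\Re\zeta^\ell$ is odd under $\sigma_{e_0}$. As $\ell\ge2$, the polynomial $\mu=\Re\zeta^\ell/(\theta\cdot e_0)$ is not constant on $\Sp$. By \eqref{fold}, $(\theta\cdot e_0)(\mu-c)_+\in\mathcal C$ for all $c$. As $c$ increases to $\max_\Sp\mu$, these functions are nonzero and the measure of their support tends to $0$. This contradicts \eqref{RH}, and Theorem \ref{t:lut} follows.
\end{proof}

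\begin{thebibliography}{BLNP}

\bibitem[AC]{AC} H. W. Alt and L. A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981).

\bibitem[Ba]{Ba} M. Baur, \emph{Sums of Dirichlet eigenvalues in proximity of the disk and the ball}, arXiv:2610.13256.

\bibitem[BDV]{BDV} L. Brasco, G. De Philippis and B. Velichkov, \emph{Faber--Krahn inequalities in sharp quantitative form}, Duke Math. J. 164 (2015).

\bibitem[BC]{BC} H. Brezis and X. Cabr\'e, \emph{Some simple nonlinear PDE's without solutions}, Boll. Unione Mat. Ital. (8) 1-B (1998).

\bibitem[BSo]{BSo} F. Brock and A. Yu. Solynin, \emph{An approach to symmetrization via polarization}, Trans. Amer. Math. Soc. 352 (2000).

\bibitem[BLNP]{BLNP} D. Bucur, J. Lamboley, M. Nahon and R. Prunier, \emph{Sharp quantitative stability of the Dirichlet spectrum near the ball}, Comm. Pure Appl. Math.; arXiv:2304.10916.

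\bibitem[BSc]{BSc} A. Burchard and M. Schmuckenschl\"ager, \emph{Comparison theorems for exit times}, Geom. Funct. Anal. 11 (2001).

\bibitem[Ch]{Ch} M. Christ, \emph{A sharpened Riesz--Sobolev inequality}, arXiv:1706.02007.

\bibitem[DET]{DET} G. David, M. Engelstein and T. Toro, \emph{Free boundary regularity for almost-minimizers}, Adv. Math. 350 (2019).

\bibitem[Da]{Da} E. B. Davies, \emph{Heat kernels and spectral theory}, Cambridge Univ. Press, 1989.

\bibitem[FL1]{FL1} R. L. Frank and S. Larson, \emph{Two-term spectral asymptotics for the Dirichlet Laplacian in a Lipschitz domain}, J. Reine Angew. Math. 766 (2020).

\bibitem[FL2]{FL2} R. L. Frank and S. Larson, \emph{Semiclassical inequalities for Dirichlet and Neumann Laplacians on convex domains}, arXiv:2410.04769.

\bibitem[FL3]{FL3} R. L. Frank and S. Larson, \emph{An asymptotic shape optimization problem for Riesz means of Laplacian eigenvalues}, arXiv:2604.18262.

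\bibitem[FJ]{FJ} N. Fusco and V. Julin, \emph{A strong form of the quantitative isoperimetric inequality}, Calc. Var. Partial Differential Equations 50 (2014).

\bibitem[Ha]{Ha} I. Halperin, \emph{The product of projection operators}, Acta Sci. Math. (Szeged) 23 (1962).

\bibitem[He]{He} A. Henrot, \emph{Extremum problems for eigenvalues of elliptic operators}, Birkh\"auser, 2006.

\bibitem[Ka]{Ka} D. Kalaj, \emph{Regularized Dirichlet traces: stability of the ball and boundary corrections}, arXiv:2612.05982.

\bibitem[La]{La} S. Larson, \emph{Asymptotic shape optimization for Riesz means of the Dirichlet Laplacian over convex domains}, J. Spectr. Theory 9 (2019).

\bibitem[LW]{LW} G. F. Lawler and W. Werner, \emph{The Brownian loop soup}, Probab. Theory Related Fields 128 (2004).

\bibitem[Lu]{Lu} J. M. Luttinger, \emph{Generalized isoperimetric inequalities}, J. Math. Phys. 14 (1973).

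\bibitem[MS]{MS} J. Ma\l ecki and G. Serafin, \emph{Dirichlet heat kernel for the Laplacian in a ball}, Potential Anal. 52 (2020).

\bibitem[Se]{Se} R. Seeley, \emph{An estimate near the boundary for the spectral function of the Laplace operator}, Amer. J. Math. 102 (1980).

\bibitem[VS]{VS} J. Van Schaftingen, \emph{Explicit approximation of the symmetric rearrangement by polarizations}, Arch. Math. 93 (2009).

\bibitem[Zh]{Zh} Q. S. Zhang, \emph{The boundary behavior of heat kernels of Dirichlet Laplacians}, J. Differential Equations 182 (2002).

\end{thebibliography}

\end{document}
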